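\documentclass[11pt,twoside]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\PO}{\operatorname{PO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\BR}{{\bf R}}
\newcommand{\lieg}{{\mathfrak g}}
\newcommand{\liep}{{\mathfrak p}}
\newcommand{\lien}{{\mathfrak n}}
\newcommand{\lier}{{\mathfrak r}}

\begin{document}

\title[Normal forms for conformal fields in any signature]{Normal forms for conformal vector fields in arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a conformal vector field on a smooth pseudo-Riemannian manifold of dimension at least three is smoothly conjugate, near any of its singularities, to its holonomy field on the Einstein universe. This answers a question of Frances and Melnick, with no assumption on the signature or on the differential of the flow. If the field is not linearizable, the conformal curvature vanishes to infinite order at the singularity. In particular, on a real-analytic manifold of any signature, either the field is analytically linearizable or the metric is conformally flat.
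\end{abstract}

\maketitle

\section{Introduction}

A vector field $X$ on a pseudo-Riemannian manifold $(M,g)$ is \emph{conformal} if its local flow preserves the class $[g]$. This article describes such fields near a \emph{singularity}, that is, a point $x_0$ where $X$ vanishes. Throughout, $M$ is connected, $g$ has signature $(p,q)$ with $p\le q$, and $n=p+q\geq 3$.

The basic examples live on the Einstein universe $\Ein^{p,q}=G/P$, where $G=\PO(p+1,q+1)$ and $P$ is the stabilizer of a point $o$. Each element of the Lie algebra $\liep$ of $P$ generates a conformal field vanishing at $o$, called a \emph{M\"obius field}. On a general manifold, the normal Cartan connection turns the $2$-jet of $X$ at $x_0$ into a M\"obius field $X_h$, defined up to conjugacy in $P$. This is the \emph{holonomy field} of $X$ at $x_0$. The following question was raised by Frances \cite[Question 1.1]{frances} and by Frances and Melnick \cite[Question 1.1]{fm}.

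\begin{question}\label{quest}
Is the germ of $X$ at $x_0$ always conjugate to the germ of $X_h$ at $o$?
\end{question}

The answer is known to be positive in Riemannian signature \cite[Theorem 1.2]{frances} (see also \cite{aleks}). Frances and Melnick showed that it is positive for analytic Lorentzian metrics, and for analytic metrics of any signature when the differential of the flow at $x_0$ is semisimple \cite[Theorems 1.2 and 1.3]{fm}. In both cases they proved that $X$ is linearizable unless $g$ is conformally flat. For smooth metrics they treated flows with bounded differential at $x_0$; if such a flow is not linearizable, they found a conformally flat open set with $x_0$ in its closure \cite[Theorem 1.4]{fm}.

Singularities with trivial differential have since been studied for general parabolic geometries \cite{cap-melnick,melnick-neusser,kruglikov-the,erickson}, and the zero sets of conformal fields have been described in all signatures \cite{derdzinski}. The Lorentzian theorem of \cite{fm} was recently sharpened for \emph{closed} analytic Lorentzian manifolds in \cite{dfmpz}, where it is noted that no classification of local normal forms is available in the smooth setting.

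\subsection{Statement of results}

The first theorem removes the hypotheses on the signature and on the differential from the analytic results of \cite{fm}.

\begin{theorem}\label{thm.analytic}
Let $(M,g)$ be an analytic pseudo-Riemannian manifold of dimension $n\geq 3$ and of any signature. Let $X$ be a conformal vector field with a singularity $x_0$. Then at least one of the following holds:
\begin{enumerate}
\item $X$ is analytically linearizable near $x_0$;
\item $(M,g)$ is conformally flat.
\end{enumerate}
In either case $X$ is analytically conjugate to $X_h$ near $x_0$.
\end{theorem}

It is a consequence of the following statement about smooth metrics.

\begin{theorem}\label{thm.jets}
Let $(M,g)$ be a smooth pseudo-Riemannian manifold of dimension $n\ge3$, and let $X$ be a conformal vector field with a singularity $x_0$. If $X$ is not smoothly linearizable near $x_0$, then the Weyl tensor (the Cotton tensor if $n=3$) vanishes to infinite order at $x_0$.
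\end{theorem}

One cannot conclude here that some open set is conformally flat. Section \ref{sec.example} gives, in every non-Riemannian signature, a non-linearizable conformal field for a smooth metric that is nowhere conformally flat. So in the smooth category Question \ref{quest} cannot be reduced to Liouville's theorem. The answer is nevertheless positive, and this is our main result.

\begin{theorem}\label{thm.smooth}
Let $(M,g)$ be a smooth pseudo-Riemannian manifold of dimension $n\ge3$, and let $X$ be a conformal vector field with a singularity $x_0$. Then some $C^\infty$ diffeomorphism from a neighborhood of $x_0$ to a neighborhood of $o$ sends $x_0$ to $o$ and $X$ to $X_h$.
\end{theorem}

\subsection{Summary of the article}

As in \cite{nagano,frances,fm}, we compare the action of the flow on curves issuing from $x_0$ with the action of the holonomy on their developments. The proofs in \cite{fm} look for an open set on which the flow is stable, and go through the possible holonomies. We use a single orbit of the nilpotent part of $X_h$ instead, and we follow all the derivatives of the curvature along it. They vanish when contracted with the direction of the orbit, and irreducibility of the isotropy representation then forces them to vanish altogether. The contraction argument is a real, dynamical counterpart of one used by Biswas and McKay \cite{biswas-mckay} for holomorphic Cartan geometries along rational curves.

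Section \ref{sec.background} contains the geometric background, and Section \ref{sec.holonomy} the vanishing criterion just described. Theorems \ref{thm.analytic} and \ref{thm.jets} are proved in Section \ref{sec.jets}. Theorem \ref{thm.smooth} occupies Section \ref{sec.smooth}. There the conjugacy is built to infinite order at $x_0$, then along a set of trapped orbits, then along the center manifold, and finally on a neighborhood. The last two stages adapt classical techniques of Sternberg \cite{sternberg}, Nelson \cite{nelson} and Belitskii \cite{belitskii}.

\section{Geometric background}\label{sec.background}

A smooth function or tensor field is \emph{flat} on a set if all its derivatives, including that of order zero, vanish there. For the property of metrics we always say \emph{conformally flat}. We write $O(\eta^\infty)$ for a quantity that is $O(\eta^m)$ for every $m$.

\subsection{The model space}

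Let $E=\BR e_0\oplus\BR^{p,q}\oplus\BR e_{n+1}$, where $e_0$ and $e_{n+1}$ are null, orthogonal to $\BR^{p,q}$, and satisfy $\langle e_0,e_{n+1}\rangle=1$. Let $Q$ be the quadratic form of $\BR^{p,q}$. The space $\Ein^{p,q}$ is the set of null lines of $E$, and $o=[e_0]$. The Lie algebra of $G$ is graded:
$$\lieg=\lien^-\oplus\lier\oplus\lien^+,\qquad \liep=\lier\oplus\lien^+ .$$
Here $\lier\cong\mathfrak{co}(p,q)$ is the stabilizer of the lines $[e_0]$ and $[e_{n+1}]$, and $\lien^-\cong\BR^{p,q}$ is abelian. Since $n\geq3$, the $\liep$-module $\lieg/\liep$ is irreducible.

We identify $\lien^-$ with an open subset of $\Ein^{p,q}$ by the chart
$$z\mapsto e^z.o=[e_0+z-\tfrac12Q(z)e_{n+1}].$$
An element $\xi\in\lieg$ and the vector field generating $\{e^{t\xi}\}$ on $\Ein^{p,q}$ are denoted by the same letter. In the chart, $\xi(z)$ is the $\lien^-$-component of $\Ad(e^{-z})\xi$. If $\xi\in\lier$, this is the linear field $z\mapsto[\xi,z]$.

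\subsection{The Cartan bundle and its curvature}\label{sec.cartan}

Let $\pi:B\to M$ be the normal Cartan bundle of $[g]$ and $\omega$ its Cartan connection \cite{sharpe}. For $\xi\in\lieg$, let $\hat\xi$ be the vector field on $B$ with $\omega(\hat\xi)=\xi$, and let $\exp(b,\xi)$ be the image of $b$ under its time-one flow. The curvature function is $\kappa(\xi,\eta)=d\omega(\hat\xi,\hat\eta)+[\xi,\eta]$. It vanishes when $\xi\in\liep$, the Weyl and Cotton tensors are among its components, and it vanishes identically exactly when $g$ is conformally flat.

Put $\kappa_0=\kappa$ and $\kappa_{j+1}(\xi,\cdot)=\hat\xi.\kappa_j$. Then $\kappa_j$ is a $P$-equivariant function from $B$ to
$${\bf V}_j=(\lieg^*)^{\otimes j}\otimes\Lambda^2(\lieg/\liep)^*\otimes\lieg ,$$
which we view inside the $G$-module $(\lieg^*)^{\otimes j}\otimes\Lambda^2\lieg^*\otimes\lieg$. Equivariance gives
\begin{equation}\label{eq.vertical}
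\kappa_{j+1}(Z,\cdot)=-Z.\kappa_j\qquad (Z\in\liep).
\end{equation}
For $v\in\lieg$, we denote by $\iota_v$ the contraction with $v$ in the first argument of the factor $\Lambda^2\lieg^*$.

A conformal field $Y$ lifts to a $P$-invariant field $\tilde Y$ on $B$ preserving $\omega$. In terms of $A_Y=\omega(\tilde Y)$, the equation $\mathcal L_{\tilde Y}\omega=0$ reads
\begin{equation}\label{eq.killing}
\hat\xi.A_Y+[\xi,A_Y]=\kappa(\xi,A_Y)\qquad(\xi\in\lieg).
\end{equation}
This is the prolongation of the conformal Killing equation, and it is obtained from that equation by differentiation (see \cite{cap,gover-silhan}). More precisely, $Y\mapsto A_Y$ is a natural linear differential operator defined on \emph{all} vector fields, and $\tilde Y=\omega^{-1}(A_Y)$ is a $P$-invariant lift of $Y$. The form $\mathcal L_{\tilde Y}\omega$, which is the difference of the two sides of \eqref{eq.killing}, is given by a linear differential operator applied to the trace-free part of $\mathcal L_Yg$.

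We say that $Y$ is \emph{conformal to infinite order} along a submanifold $W$ if this trace-free part is flat on $W$. Then \eqref{eq.killing} holds up to an error that is flat on $\pi^{-1}(W)$. If moreover $Y$ is tangent to $W$, the flow of $\tilde Y$ preserves $\omega$ and all the $\kappa_j$ at the points of $\pi^{-1}(W)$.

\subsection{Short paths}\label{sec.paths}

Fix $b_0\in B$ and a Euclidean norm on $\lieg$. Through $\omega$, the norm defines a Riemannian distance $d$ on $B$. Choose $\ell>0$ so that the closed ball $\mathcal K$ of radius $4\ell$ about $b_0$ is compact. A \emph{short path} is an absolutely continuous path $\beta:[0,1]\to\lien^-$ with $\beta(0)=0$ and length at most $\ell$. It is the development of the path $\hat\beta$ in $\mathcal K$ defined by
$$\hat\beta(0)=b_0,\qquad \omega(\hat\beta')=\beta'.$$

\begin{lemma}\label{lem.strip}
Let $\beta_0,\beta_1$ be short paths and $\eta=\sup|\beta_1-\beta_0|$. The following estimates hold, with constants independent of the paths.
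\begin{enumerate}
\item $d(\hat\beta_0(s),\hat\beta_1(s))=O(\eta)$ for all $s$.
\item If $\kappa$ is flat on the image of $\hat\beta_0$, then
$$d\big(\hat\beta_1(1),\,\exp(\hat\beta_0(1),\beta_1(1)-\beta_0(1))\big)=O(\eta^\infty).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $v=\beta_1-\beta_0$. The paths $\beta_\tau=\beta_0+\tau v$, $\tau\in[0,1]$, are short. Let $\varepsilon=\omega(\partial_\tau\hat\beta_\tau)-v$. Since $\lien^-$ is abelian, the definition of $\kappa$ gives
\begin{equation}\label{eq.variation}
\partial_s\varepsilon=\kappa(\beta_\tau',v+\varepsilon)-[\beta_\tau',\varepsilon],\qquad\varepsilon|_{s=0}=0 .
\end{equation}
By Gronwall's lemma, $|\varepsilon|\le C\eta\sup_s|\kappa(\hat\beta_\tau(s))|$. This proves (1). Under the hypothesis of (2), the supremum is $O(\eta^\infty)$ by (1) and Taylor's formula. The curve $\tau\mapsto\hat\beta_\tau(1)$ then has $\omega$-velocity $v(1)+O(\eta^\infty)$, and (2) follows.
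\end{proof}

\begin{lemma}\label{lem.flatpoint}
Suppose that $\kappa$ is flat at $b$, and put $T(z)=\exp(b,z)$ for $z\in\lien^-$ near $0$. Let $Y$ be conformal to infinite order at $\pi(b)$. Then $T^*\omega-dz$ and $A_Y(T(z))-\Ad(e^{-z})A_Y(b)$ are flat at $0$. Consequently, in the chart $\pi\circ T$, a metric of $[g]$ agrees with $Q$ and the field $Y$ agrees with the field $A_Y(b)$ of the model, up to terms that are flat at $0$.
\end{lemma}

\begin{proof}
Equation \eqref{eq.variation}, applied to the paths $s\mapsto s(z+\tau v)$ with base point $b$, gives $(T^*\omega)_z(v)-v=O(|z|^\infty)|v|$. By \eqref{eq.killing}, the derivative of $s\mapsto\Ad(e^{sz})A_Y(T(sz))$ is $O(|z|^\infty)$ on $[0,1]$. The last assertion follows by reducing modulo $\liep$.
\end{proof}

\section{Holonomy}\label{sec.holonomy}

Let $X$ be a conformal field vanishing at $x_0$, and let $b_0\in\pi^{-1}(x_0)$. The holonomy field is $X_h=A_X(b_0)\in\liep$. If $\phi^t$ denotes the local flow of $\tilde X$ and $h^t=e^{tX_h}$, then $\phi^t(b_0)=b_0h^t$. Changing $b_0$ conjugates $X_h$ in $P$.

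We call the holonomy \emph{linear} if $X_h\in\lier$ for some choice of $b_0$. In that case
$$\phi^t(\exp(b_0,z))=\exp(b_0,(\Ad h^t)z)\,h^t\qquad(z\in\lien^-),$$
so the chart $z\mapsto\pi(\exp(b_0,z))$ conjugates $X$ to the linear field $X_h$ \cite[Proposition 4.2]{frances}. The chart is analytic if $g$ is. All three theorems therefore hold when the holonomy is linear. \emph{From here to the end of Section \ref{sec.smooth} we assume that it is not.}

\subsection{Jordan decomposition}\label{sec.jordan}

Write $X_h=H+J+N$, where the three terms commute, $H$ is diagonalizable over $\BR$, $J$ is semisimple with imaginary spectrum, and $N$ is nilpotent. There is $a\in\BR$ with $He_0=ae_0$ and $Je_0=Ne_0=0$.

The spaces $E_{\pm}=\ker(H+J\mp a)$ are in duality, so $E_-$ contains a vector $f$ with $\langle f,e_0\rangle=1$. It is null if $a\ne0$, and can be made null by adding a multiple of $e_0$ if $a=0$. The group $P$ is transitive on the null lines not orthogonal to $e_0$. After changing $b_0$, we may thus assume that $H,J\in\lier$. We choose the norm of Section \ref{sec.paths} so that, on $\lien^-$, the maps $e^{tJ}$ are isometries and the eigenspaces of $H$ are orthogonal. Put
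$$F=\ker(H-a)\subset E,\qquad W=\{z\in\lien^-:[H,z]=0\}.$$
The space $F$ is totally isotropic if $a\neq0$ and nondegenerate if $a=0$. The points of $W$ are the null lines of $F$ that lie in the chart.

\begin{lemma}\label{lem.orbit}
\begin{enumerate}
\item The vector $e_0$ belongs to $N(F)$.
\item If $e\in N(F)\cap\ker N$ is nonzero, there are $k\geq1$ and a null vector $f\in F$ with $N^kf=e$. In particular $k!\,t^{-k}e^{tN}f\to e$ as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $e_0\notin N(E_+)$, some $f\in E_-$ is orthogonal to $N(E_+)$ and satisfies $\langle f,e_0\rangle=1$. Then $Nf=0$, and as above we can take $f$ null. So $X_h$ preserves $[f]$ and the holonomy is linear, contrary to our assumption. Since $E_+\subset F$, this proves (1).

For (2), write $e=N^kf$ with $f\in F$ and $k$ maximal. If $a\neq0$, then $f$ is null. Suppose $a=0$. As $e\notin N^{k+1}(F)$, there is $f'\in F\cap\ker N^{k+1}$ with $\langle e,f'\rangle\ne0$. The vector $w=N^kf'$ lies in $N(F)\cap\ker N$, so it is null, and $\langle f,w\rangle=\pm\langle e,f'\rangle\neq0$. Adding a suitable multiple of $w$ to $f$ makes it null without changing $N^kf$.
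\end{proof}

\subsection{A vanishing criterion}

\begin{lemma}\label{lem.algebra}
Let $\Theta_j\in{\bf V}_j$, $j\geq0$, satisfy $\Theta_{j+1}(Z,\cdot)=-Z.\Theta_j$ for all $Z\in\liep$. If there is $v\in\lieg\setminus\liep$ with $\iota_v\Theta_j=0$ for all $j$, then $\Theta_j=0$ for all $j$.
\end{lemma}

\begin{proof}
Let $\mathfrak k$ be the space of $v\in\lieg$ such that $\iota_v\Theta_j=0$ for all $j$. It contains $\liep$. For $Z\in\liep$ and $v\in\mathfrak k$,
$$\iota_{[Z,v]}\Theta_j=Z.(\iota_v\Theta_j)-\iota_v(Z.\Theta_j)=(\iota_v\Theta_{j+1})(Z,\cdot)=0.$$
So $\mathfrak k/\liep$ is a nonzero submodule of $\lieg/\liep$, and $\mathfrak k=\lieg$.
\end{proof}

In any $\lieg$-module, or in ${\bf V}_j$, a superscript $0$ will denote the projection onto the kernel of $H$ along its other eigenspaces.

\begin{proposition}\label{prop.key}
Let $\beta$ be a path in $W$ such that $e^{tN}.\beta$ is a short path for every $t\geq0$. If the field $N$ does not vanish at $\beta(1)$, then $\kappa_j^0(\hat\beta(1))=0$ for all $j$.
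\end{proposition}

\begin{proof}
The paths $\beta_t=h^t.\beta=e^{tJ}e^{tN}.\beta$ are short. Write $h^te^{\beta(s)}=e^{\beta_t(s)}p_t(s)$ with $p_t(s)\in P$, so that $p_t(0)=h^t$. The curves $\phi^t\circ\hat\beta$ and $\hat\beta_t\,p_t$ both start at $b_0h^t$ and have $\omega$-velocity $\beta'$. Hence
\begin{equation}\label{eq.equiv}
\phi^t(\hat\beta(s))=\hat\beta_t(s)\,p_t(s)
\end{equation}
as long as the left side is defined. The right side projects into the compact set $\pi(\mathcal K)$, so this is the case for all $t\geq0$.

Fix $j$, and put $z_t=\beta_t(1)$ and $\Phi_t=e^{z_t}.\kappa_j(\hat\beta_t(1))$. Since $\kappa_j$ is $P$-equivariant and invariant under $\phi^t$, equation \eqref{eq.equiv} gives $\Phi_t=h^t.\Phi_0$. As $h^t$ centralizes $N$,
\begin{equation}\label{eq.contract}
h^t.(\iota_N\Phi_0)=\iota_N\Phi_t=e^{z_t}.\big(\iota_{\Ad(e^{-z_t})N}\,\kappa_j(\hat\beta_t(1))\big).
\end{equation}
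The last contraction depends only on the class of $\Ad(e^{-z_t})N$ modulo $\liep$, which is $N(z_t)$. Moreover $|z_t|\le\ell$, and $\kappa_j$ is bounded on $\mathcal K$. So \eqref{eq.contract} is $O(|N(z_t)|)$. The bounded rational curve $e^{tN}.z_0$ converges as $t\to\infty$, necessarily to a zero of $N$. Hence $|N(z_t)|=|N(e^{tN}.z_0)|\to0$, and $h^t.(\iota_N\Phi_0)\to0$.

On the kernel of $H$, the flow $h^t$ is the product of a relatively compact flow and a polynomial one, so no nonzero vector tends to $0$. Therefore $(\iota_N\Phi_0)^0=0$. Both $N$ and $e^{z_0}$ commute with $H$, so this means that
$$\iota_v\,\kappa_j^0(\hat\beta(1))=0,\qquad\text{where } v=\Ad(e^{-z_0})N\notin\liep .$$
The relations \eqref{eq.vertical} are linear and $H$-equivariant, so the tensors $\kappa_j^0(\hat\beta(1))$ satisfy them too. Lemma \ref{lem.algebra} concludes the proof.
\end{proof}

\begin{remark}\label{rem.key}
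The invariance of $\omega$ and $\kappa_j$ was used only along the orbits of the points of $\hat\beta$. So the proposition still holds if $X$ is merely conformal to infinite order along a submanifold which contains $\pi\circ\hat\beta$ and to which $X$ is tangent.
\end{remark}

\section{Proofs of Theorems \ref{thm.analytic} and \ref{thm.jets}}\label{sec.jets}

\begin{proposition}\label{prop.jets}
If the holonomy is not linear, then $\kappa$ is flat at $b_0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem.orbit} there is a null vector $f\in F$ with $N^kf=e_0$ and $k\geq1$. The rational curve $c(s)=[s^ke^{N/s}f]$ extends smoothly to $s=0$, with $c(0)=o$. For small $s$ it lies in $W$, and
$$e^{tN}.c(s)=c\Big(\frac s{1+ts}\Big)\qquad(s,t\geq0).$$
So for small $\delta>0$ the path $\beta_\delta(s)=c(\delta s)$ and all its forward images under $e^{tN}$ are short. The field $N$ does not vanish at $c(\delta)$, because $N$ is nilpotent and $Nf\ne0$. Proposition \ref{prop.key} gives $\kappa_j^0(\hat\beta_\delta(1))=0$. Letting $\delta\to0$, we get $\kappa_j^0(b_0)=0$.

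On the other hand, $\kappa_j(b_0)=\kappa_j(\phi^t(b_0))=h^{-t}.\kappa_j(b_0)$. Thus $\kappa_j(b_0)$ is annihilated by $X_h$, hence by its Jordan component $H$. So $\kappa_j(b_0)=\kappa_j^0(b_0)=0$ for all $j$.
\end{proof}

Theorem \ref{thm.jets} follows at once. If $g$ is analytic, so is $\kappa$, which therefore vanishes identically, and $(M,g)$ is conformally flat. By Lemma \ref{lem.flatpoint}, the analytic chart $z\mapsto\pi(\exp(b_0,z))$ then takes $X_h$ to $X$. This proves Theorem \ref{thm.analytic}.

\section{The smooth setting: proof of Theorem \ref{thm.smooth}}\label{sec.smooth}

We identify a neighborhood of $x_0$ with a neighborhood of $0$ in $\lien^-$ by the chart $\pi\circ T$, where $T(z)=\exp(b_0,z)$. Let ${\bf g}=|\det g|^{-1/n}g$ be the tensor density representing $[g]$, so that $\mathcal L_X{\bf g}=0$. By Proposition \ref{prop.jets} and Lemma \ref{lem.flatpoint},
\begin{equation}\label{eq.contact}
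X-X_h\ \text{ and }\ {\bf g}-Q\ \text{ are flat at }0 .
\end{equation}

Take linear coordinates $z=(x,y)$ in which $W=\{y=0\}$ and $H=\sum\mu_iz_i\partial_{z_i}$. The weight $\mu_i$ is zero exactly for the $x$-coordinates. A tensor field, a tensor density, or a map to $\lien^-$ has a \emph{Taylor series along $W$}. This is a formal series in $y$ whose coefficients are smooth functions of $x$ on a common neighborhood of $0$. By Borel's lemma, every such series comes from a smooth object. We write $\equiv$ for equality of these series near $0$.

The field $H$ acts diagonally on the terms of such a series. For example, it multiplies $f(x)y^m\partial_{z_i}$ by $\langle m,\mu\rangle-\mu_i$. The terms that it annihilates are called \emph{resonant}. If $H=0$, then $W=\lien^-$, the relation $\equiv$ is equality, and the first and fifth steps below are empty.

Let $B_r$ be the open ball of radius $r$ about $0$ in $\lien^-$. We fix a smooth function $\chi:\BR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

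\subsection{First step: making $H$ a symmetry along $W$}

\begin{lemma}\label{lem.V}
Near $0$ there is a vector field $V$ commuting with $X$ such that $V-H$ is flat at $0$. Its zero set is a submanifold of dimension $\dim W$, and at each zero the differential of $V$ is conjugate to $\ad H|_{\lien^-}$.
\end{lemma}

\begin{proof}
The spectrum of $A_X(b)$ on $E$ depends only on $\pi(b)$. For $\pi(b)$ near $x_0$, the real parts of the eigenvalues cluster around the eigenvalues $\lambda$ of $H$. Let $\Pi_\lambda(b)$ be the corresponding spectral projections. They are smooth, $P$-equivariant and $\tilde X$-invariant, and the adjoint of $\Pi_\lambda$ is $\Pi_{-\lambda}$. With $\nabla=d+[\omega,\cdot\,]$, put
$$S=\sum_\lambda\lambda\,\Pi_\lambda,\qquad \theta=\sum_\lambda\Pi_\lambda\nabla\Pi_\lambda,\qquad\omega'=\omega+\theta .$$
Then $S$ takes values in $\lieg$ and $S(b_0)=H$. Differentiating the relations $\Pi_\lambda\Pi_\nu=\delta_{\lambda\nu}\Pi_\lambda$ and $\sum\Pi_\lambda=1$ shows that the horizontal, equivariant form $\theta$ takes values in $\lieg$, and that $[\theta,\Pi_\nu]=-\nabla\Pi_\nu$. Hence
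\begin{equation}\label{eq.parallel}
dS+[\omega',S]=0 .
\end{equation}

By Lemma \ref{lem.flatpoint}, $\Pi_\lambda(T(z))-e^{-z}\Pi_\lambda(b_0)e^z$ is flat at $0$, and therefore so is $T^*\theta$. Thus $\omega'$ is an $\tilde X$-invariant Cartan connection over a neighborhood of $x_0$. The field $V=\pi_*(\omega'^{-1}S)$ is well defined and commutes with $X$, and $V-H$ is flat at $0$.

The zeros of $V$ are found as in \cite{cgh}. Let $\exp'$ be the exponential map of $\omega'$, and let $b$ be any point with $S(b)=H$. By \eqref{eq.parallel},
$$S(\exp'(b,z))=\Ad(e^{-z})H=H+[H,z]\qquad(z\in\lien^-).$$
In the chart $\pi\circ\exp'(b,\cdot)$, the field $V$ therefore vanishes exactly on $W$, and has linear part $\ad H$ at $0$. Also $S(\exp'(b,z))=H$ for $z\in W$. We apply this first to $b_0$, and then to the points $\exp'(b_0,z)$ with $z\in W$.
\end{proof}

\begin{proposition}\label{prop.step1}
After a change of coordinates that differs from the identity by a map flat at $0$, we have $[H,X]\equiv0$. Moreover there is a symmetric tensor density $\bar{\bf g}$, with $\bar{\bf g}-Q$ flat at $0$, such that $\mathcal L_X\bar{\bf g}\equiv0$ and $\mathcal L_H\bar{\bf g}\equiv0$.
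\end{proposition}

\begin{proof}
The zero set of $V$ is the graph over $W$ of a function flat at $0$, and we straighten it to $W$. Next, the spectral projections of $DV(x,0)$ give a change of coordinates, linear in $y$, after which $V=H+O(|y|^2)$.

The eigenvalues of $DV(x,0)$ do not depend on $x$, so the Poincar\'e--Dulac procedure applies on a fixed neighborhood of $0$ in $W$. A nonresonant term $f(x)y^m\partial_{z_i}$ of $V$ is removed by replacing $z_i$ with $z_i-f(x)y^m/(\langle m,\mu\rangle-\mu_i)$, and the other changes to $V$ are of higher order in $y$. All the coefficients that occur are flat at $0$. By Borel's lemma we reach coordinates in which \eqref{eq.contact} still holds and $V=H+V_+$, with $V_+=O(|y|^2)$ and $[H,V_+]\equiv0$.

Let $X_*$ be the nonresonant part of the series of $X$. Since $\ad V$ preserves the eigenspaces of $\ad H$, we have $[V,X_*]=0$. As $\ad V_+$ raises the order in $y$, the terms of lowest order in $X_*$ commute with $H$. So $X_*=0$, that is, $[H,X]\equiv0$. In particular $X$ is tangent to $W$.

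Finally, let $\bar{\bf g}$ realize the resonant part of the series of ${\bf g}$. On series, $\mathcal L_X$ commutes with $\mathcal L_H$, so $\mathcal L_X\bar{\bf g}\equiv0$. Since $\mathcal L_HQ=0$ for the density $Q$, the difference $\bar{\bf g}-Q$ is flat at $0$.
\end{proof}

The density $\bar{\bf g}$ defines a conformal structure near $0$, for which $X$ and $H$ are conformal to infinite order along $W$. \emph{From now on, $B$, $\omega$, $\kappa$ and $\ell$ refer to this structure.} The triple $(\bar{\bf g},X,H)$ has the same Taylor series at $0$ as $(Q,X_h,H)$. We can therefore choose $b_0$ above $0$ with $A_X(b_0)=X_h$ and $A_H(b_0)=H$.

\begin{lemma}\label{lem.overW}
Let $\beta$ be a short path in $W$. Then $\pi\circ\hat\beta$ lies in $W$, and $\kappa_j=\kappa_j^0$ along $\hat\beta$ for all $j$.
\end{lemma}

\begin{proof}
Put $f=A_H-H$. The value of the field $H$ at $\pi(b)$ is $\pi_*\omega^{-1}(f(b))$, so $|y(\pi(b))|\le C|f(b)|$ on $\mathcal K$. For $\xi\in W$ we have $[\xi,H]=0$ and $\kappa(\xi,H)=0$. So \eqref{eq.killing}, with its error term, gives
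$$\hat\xi.f=-[\xi,f]+\kappa(\xi,f)+O(|\xi|\,|y|)=O(|\xi|\,|f|).$$
Since $f(b_0)=0$, Gronwall's lemma shows that $f=0$ along $\hat\beta$. Hence $\hat\beta$ lies above $W$. At its points the lift $\tilde H$ annihilates $\kappa_j$ and equals the vertical field $\hat H$. By \eqref{eq.vertical}, $H.\kappa_j=0$ there.
\end{proof}

\subsection{Second step: the trapped set in the model}

For $r>0$, define the compact semialgebraic set
$$K_r=\{x\in W: e^{tN}.x\in\overline{B_r}\ \text{ for all }t\geq0\}.$$

\begin{lemma}\label{lem.dense}
Every zero of $N$ in $W\cap B_r$ is a limit of points of $K_r$ at which $N$ does not vanish.
\end{lemma}

\begin{proof}
Let $\mathcal O\subset E$ be the open convex cone of vectors $v_0e_0+v'+v_{n+1}e_{n+1}$ with $|v'|<rv_0$. The null lines that meet $\mathcal O$ are the points of $B_r$. A zero of $N$ in $W\cap B_r$ has the form $[e]$, with $e\in\mathcal O\cap F\cap\ker N$ null. If $e\in N(F)$, Lemma \ref{lem.orbit} gives a nonconstant orbit converging to $[e]$, and its points lie in $K_r$ for large times.

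Suppose $e\notin N(F)$. Take a null vector $f\in F$ with $N^kf=e_0$ and $k\ge1$. If $a\neq0$, put $e_\delta=e$. If $a=0$, there is $w\in F\cap\ker N$ with $\langle e,w\rangle=1$. The implicit function theorem then gives $e_\delta=e+\eta(\delta)w$, with $\eta(\delta)\to0$ as $\delta\to0$, such that $e_\delta+\delta f$ is null. In both cases $[e_\delta+\delta f]$ is a point of $W$ tending to $[e]$, at which $N$ does not vanish for $\delta>0$, and
$$e^{tN}(e_\delta+\delta f)=e_\delta+\delta e^{tN}f .$$
There is $t_0$ such that $e^{tN}f\in\mathcal O$ for $t\geq t_0$. For small $\delta>0$, the right side lies in $\mathcal O$ for $t\in[0,t_0]$ by continuity, and for $t\geq t_0$ by convexity.
\end{proof}

We use the following facts on semialgebraic sets \cite[Chapters 2 and 9]{bcr}.
\begin{itemize}
\item A compact semialgebraic set has a semialgebraic triangulation with any prescribed point as a vertex.
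\item A continuous semialgebraic map is semialgebraically trivial over each piece of a finite semialgebraic partition of its target, compatibly with a given semialgebraic subset (Hardt's theorem).
\item In a semialgebraic family of continuous functions on $[0,1]$, each function is piecewise $C^1$ and monotone, with a uniformly bounded number of pieces.
\item Continuous semialgebraic maps on compact sets are H\"older, and a semialgebraic function of $t$ that tends to $0$ at infinity is $O(t^{-\alpha})$ for some $\alpha>0$.
\end{itemize}

\begin{lemma}\label{lem.cone}
There are a compact set $D\subset W$, containing $K_\rho$ for all small $\rho$, and paths $\beta_x:[0,1]\to D$ from $0$ to $x$, for $x\in D$, with the following properties.
\begin{enumerate}
\item The map $(x,s)\mapsto\beta_x(s)$ is H\"older, and $\beta_{\beta_x(s)}(s')=\beta_x(ss')$.
\item For all $t\geq0$, the path $e^{tN}.\beta_x$ is short, of length at most $\ell/2$.
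\item The points where $N$ does not vanish are dense in $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Hardt's theorem there are $r_1>0$ and homeomorphisms $K_{r_1}\to K_r$ fixing $0$, for $0<r\le r_1$, which form a semialgebraic family. Triangulate $K_{r_1}$ with $0$ as a vertex. Transport the closed star of $0$ and its radial segments to $K_r$. This gives a compact neighborhood $D_r$ of $0$ in $K_r$, and paths $\beta_{r,x}$ in $D_r$ satisfying (1).

The paths $e^{tN}.\beta_{r,x}$, $t\ge0$, lie in $\overline{B_r}$ and form a single semialgebraic family with parameters $(r,t,x)$. Their coordinates are therefore piecewise $C^1$, with a bounded number of intervals of monotonicity. So these paths are absolutely continuous, of length at most $Cr$ with $C$ independent of $(r,t,x)$. Fix $r$ with $Cr\le\ell/2$.

Let $D=\{\beta_{r,x}(\epsilon):x\in D_r\}$, with $\epsilon>0$ so small that $D\subset B_r$. It is a neighborhood of $0$ in $K_r$, so it contains $K_\rho$ for small $\rho$. It is also the closure of its interior in $K_r$, so (3) follows from Lemma \ref{lem.dense}.
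\end{proof}

\subsection{Third step: conjugacy to infinite order on the trapped set}

\begin{proposition}\label{prop.step3}
There is a local diffeomorphism $\bar u$ fixing $0$ such that $X_1=\bar u^*X$ satisfies $[H,X_1]\equiv0$, and $X_1-X_h$ is flat on $K_\rho$ for small $\rho$.
\end{proposition}

\begin{proof}
For $x\in D$ put $\Psi(x)=\hat\beta_x(1)$. This map is continuous by Lemma \ref{lem.strip}(1), and $\hat\beta_x(s)=\Psi(\beta_x(s))$. If $N(x)\neq0$, then Proposition \ref{prop.key}, Remark \ref{rem.key} and Lemma \ref{lem.overW} give $\kappa_j(\Psi(x))=0$ for all $j$. By density, $\kappa$ is flat on $\Psi(D)$, and in particular along every $\hat\beta_x$.

Integrating \eqref{eq.killing} along $\hat\beta_x$, which lies above $W$, we obtain
$$A_X(\Psi(x))=\Ad(e^{-x})X_h,\qquad A_H(\Psi(x))=\Ad(e^{-x})H .$$
Put $u_x(z)=\pi(\exp(\Psi(x),z-x))$. By Lemma \ref{lem.flatpoint},
\begin{equation}\label{eq.ux}
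u_x^*X-X_h\ \text{ and }\ u_x^*H-H\ \text{ are flat at }x .
\end{equation}

We claim that the Taylor series of the maps $u_x$ at the points $x\in D$ come from a single smooth map. Let $x,x'\in D$ with $\delta=|x-x'|$ small, and let $|z-x|\le\delta$. Consider $\beta_x$ followed by a constant path, and $\beta_{x'}$ followed by the segment from $x'$ to $z$. These paths are short, and their uniform distance is $O(\delta^\alpha)$ for some $\alpha>0$. Lemma \ref{lem.strip}(2) gives
$$\sup_{|z-x|\le\delta}|u_x(z)-u_{x'}(z)|=O(\delta^\infty).$$
The derivatives of the $u_x$ are bounded uniformly in $x$. So the Taylor polynomials of order $m$ of $u_x$ at $x$ and of $u_{x'}$ at $x'$ differ by $O(\delta^{m+1})$ on the ball $|z-x|\le\delta$. By equivalence of norms on polynomials, their derivatives of order $i\le m$ at $x$ differ by $O(\delta^{m+1-i})$. These are the hypotheses of Whitney's extension theorem \cite{whitney}. It provides a smooth map $u$ such that $u-u_x$ is flat at $x$ for every $x\in D$. In particular $u$ is a local diffeomorphism fixing $0$.

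Write the series of the components of $u$ along $W$ as $\sum_mu_{i,m}(x)y^m$. By \eqref{eq.ux}, the map $Du(H)-H\circ u$ is flat on $D$. So the functions $(\langle m,\mu\rangle-\mu_i)u_{i,m}$ are flat on $D$. Let $\bar u$ realize the resonant part of $u$, formed by the terms with $\langle m,\mu\rangle=\mu_i$. Then $\bar u-u$ is flat on $D$, the map $\bar u$ preserves $W$, and $\bar u^*H\equiv H$. The proposition follows from \eqref{eq.ux} and $[H,X]\equiv0$.
\end{proof}

\subsection{Fourth step: conjugacy to infinite order along $W$}

\begin{proposition}\label{prop.step4}
There is a local diffeomorphism $\Omega$ fixing $0$ and preserving $W$ such that $\Omega_*X_1\equiv X_h$.
\end{proposition}

\begin{proof}
We construct $\Omega$ as a wave operator, following Nelson \cite{nelson}, with a cut-off that discards an orbit for good once it has left a ball.

Put $R=X_1-X_h$. Fix $\rho$ so small that, near $\overline{B_\rho}$, the field $R$ is defined and $[H,R]$ is flat on $W$, and that $R$ is flat on $K_\rho$. Let $\psi^t=e^{-t(J+N)}$ be the flow of $H-X_h$ on $\Ein^{p,q}$. It commutes with $H$ and preserves the closure $\overline W$ of $W$. The matrices $\psi^{\pm t}$ grow polynomially, and hence so do all the $C^j$ norms of these diffeomorphisms.

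\emph{The cut-off.} Choose $\epsilon\in(0,1)$ so that an orbit of $\psi^t$ needs time more than $\epsilon$ to pass between $B_{\rho/\sqrt2}$ and the complement of $B_\rho$. Let
$$\vartheta=\epsilon^{-1}\big(1-\chi(4|x|/\rho)\,\chi(4|y|/\rho)\big),$$
extended by $\epsilon^{-1}$ outside the chart. For $t\geq0$ define
$$c_t=\chi\Big(\int_{-1}^{t+1}\vartheta\circ\psi^s\,ds\Big).$$
These functions have $C^j$ norms of polynomial growth, and they have three further properties.
\begin{enumerate}
\item[(a)] If $c_t(z)\neq0$, then $\psi^s(z)\in B_\rho$ for all $s\in[0,t]$. Otherwise the integral would be at least $2$.
\item[(b)] On a fixed neighborhood of $0$, we have $c_s=1$ and $c_{t+s}=c_t\circ\psi^s$ for all $s\in[0,1]$ and $t\geq0$. This holds because $\vartheta$ vanishes near $0$.
\item[(c)] $H.c_t=0$ near $\overline W$, because the same is true of $\vartheta$.
\end{enumerate}
Consider the time-dependent vector field on $\Ein^{p,q}$ given by
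$$R_t=-c_t\cdot(\psi^t)^*\big(\chi((1+t)|y|)\,R\big),\qquad t\geq0 .$$
By (a), it is well defined and supported in $\overline{B_\rho}$.

\emph{Convergence.} The ball $B_\rho$ is invariant under $e^{tJ}$. So by (a), the map $\psi^t$ sends the support of $R_t$ into
$$L_t=\big\{z: |y|\le 2/(1+t),\ \ e^{sN}.z\in\overline{B_\rho}\ \text{ for }0\le s\le t\big\}.$$
These compact sets decrease to $K_\rho$ and form a semialgebraic family. Hence the distance from a point of $L_t$ to $K_\rho$ is $O(t^{-\alpha})$ for some $\alpha>0$. Since $R$ is flat on $K_\rho$, each of its derivatives is $O(t^{-\infty})$ on $L_t$. All the other factors in $R_t$ grow polynomially, so $\|R_t\|_{C^j}=O(t^{-\infty})$ for every $j$.

Define $\Omega_t$ by $\partial_t\Omega_t=R_t\circ\Omega_t$ and $\Omega_0=\mathrm{id}$. The estimate shows that $\Omega_t^{\pm1}$ converge in the $C^\infty$ topology. Let $\Omega$ be the limit of $\Omega_t$. The fields $R_t$ vanish at $0$ and are tangent to $W$, and $[H,R_t]$ is flat on $W$ by (c). So $\Omega$ fixes $0$, preserves $W$, and satisfies $\Omega_*H\equiv H$.

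\emph{Conjugacy.} Let $\varphi^s$ be the local flow of $H-X_1=(H-X_h)-R$, and let $s\in[0,1]$. By (b), on a neighborhood of $0$ independent of $s$ and $t$,
$$R_s\equiv-(\psi^s)^*R,\qquad R_{t+s}\equiv(\psi^s)^*R_t .$$
The maps $\Omega_t$ fix $0$ and are uniformly Lipschitz, so these relations can be integrated on a smaller neighborhood, again independent of $t$. The first gives $\psi^s\circ\Omega_s\equiv\varphi^s$, and the second then gives
$$\psi^s\circ\Omega_{t+s}\equiv\Omega_t\circ\psi^s\circ\Omega_s\equiv\Omega_t\circ\varphi^s .$$
Letting $t\to\infty$, we get $\psi^s\circ\Omega\equiv\Omega\circ\varphi^s$. Hence $\Omega_*(H-X_1)\equiv H-X_h$, and $\Omega_*X_1\equiv X_h$.
\end{proof}

\subsection{Fifth step: end of the proof}

We have conjugated $X$ to $X_h+R$, for a new remainder $R$ that is flat on $W$. Since $W$ is a center manifold of $X_h$, what remains is a case of the Sternberg--Belitskii theorem \cite{sternberg,belitskii}. We include the usual proof by the path method.

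The linear part $\Lambda$ of $X_h$ at $0$ commutes with $H$. It preserves the decomposition $z=(x,y_-,y_+)$ given by the signs of the $\mu_i$, which are the real parts of its eigenvalues. For suitable scalar products and some $c>0$,
$$(\Lambda y_+,y_+)\geq2c|y_+|^2,\qquad(\Lambda y_-,y_-)\le-2c|y_-|^2 .$$
Multiply $R$ and $X_h-\Lambda$ by $\chi(|z|/\epsilon)$, keeping the same notation; this does not change the germs. For $\tau\in[0,1]$, the field $X_\tau=X_h+\tau R$ is now complete on $\lien^-$ and tangent to $W$. Along its flow $\varphi_\tau^t$ we have $\dot y=\Lambda y+O(\epsilon|y|)$.

For small $\epsilon$, no orbit can enter the cone $\mathcal C_-=\{|y_+|\le2|y_-|\}$ in forward time, and $\frac d{dt}|y_-|\le-c|y_-|$ inside it. Thus, if $t\geq0$ and $\varphi_\tau^t(z)\in\mathcal C_-$, then $|y(\varphi_\tau^t(z))|\le Ce^{-ct}|y(z)|$. The symmetric statement holds for $t\le0$ and $\mathcal C_+=\{|y_-|\le2|y_+|\}$.

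Put $R_-=\chi(|y_+|/|y_-|)R$ and $R_+=R-R_-$. Since $R$ is flat on $W$, these fields are smooth and flat on $W$, and $R_\pm$ has compact support in $\mathcal C_\pm$. Define
$$Z_\tau=\int_{-\infty}^0(\varphi_\tau^t)^*R_+\,dt-\int_0^\infty(\varphi_\tau^t)^*R_-\,dt .$$
Each derivative of $\varphi_\tau^t$ in $(\tau,z)$ grows at most exponentially in $|t|$. In the two integrals, each derivative of $R_\pm$ at $\varphi_\tau^t(z)$ decays faster than any exponential, locally uniformly in $z$. So $Z_\tau$ is smooth in $(\tau,z)$ and vanishes on $W$, and $[X_\tau,Z_\tau]=R$. The flow $f_\tau$ of $Z_\tau$ is defined near $0$ for $\tau\in[0,1]$, and
$$\frac d{d\tau}f_\tau^*X_\tau=f_\tau^*\big([Z_\tau,X_\tau]+R\big)=0 .$$
Hence $f_1^*(X_h+R)=X_h$ near $0$. This completes the proof of Theorem \ref{thm.smooth}.\qed

\section{A non-linearizable field on a nowhere conformally flat manifold}\label{sec.example}

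For Riemannian metrics, a non-linearizable singularity has a conformally flat neighborhood \cite[Theorem 1.2]{frances}. In any signature, if the differential of the flow is bounded, it lies in the closure of a conformally flat open set \cite[Theorem 1.4]{fm}. No such conclusion holds in general.

\begin{proposition}
Let $1\le p\le q$ and $p+q\geq3$. On a ball there is a smooth metric of signature $(p,q)$ that admits a conformal field with a non-linearizable singularity, and for which no nonempty open set is conformally flat.
\end{proposition}

\begin{proof}
Write $\BR^{p,q}=\BR^{1,1}\oplus W$, with null coordinates $y_+,y_-$ on the first factor. Fix a non-null vector $v\in W$, and let $X=H+N$ be the M\"obius field with
$$H=y_+\partial_{y_+}-y_-\partial_{y_-},\qquad N(z)=2\langle v,z\rangle z-Q(z)v .$$
The zeros of $X$ near $0$ lie in $W=\ker DX(0)$. If $X$ were linearizable, they would fill a neighborhood of $0$ in $W$. But $X(tv)=t^2Q(v)v$, so $X$ is not linearizable.

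Let $U$ be a ball about $0$, and let $\mathcal E$ be the Fr\'echet space of smooth $X$-invariant symmetric tensor densities on $\overline U$, of the same weight as ${\bf g}$. Those of signature $(p,q)$ everywhere form an open set $\mathcal U$ containing $Q$.

Fix $z\in U$ with $y_+y_-\neq0$. The function $\tau=\log|y_+/y_-|$ is defined on the open subset of $\Ein^{p,q}$ where the homogeneous coordinates $y_\pm$ are both nonzero, and $X.\tau=2$. As $t\to\pm\infty$, the flow of $X$ converges, uniformly on compact subsets of this open set, to one of two points outside the chart. So a tensor density given along the transversal $\{\tau=\tau(z)\}$, with compact support near $z$, extends by invariance to an element of $\mathcal E$. Hence the linear map from $\mathcal E$ to the space of $3$-jets at $z$ of local $X$-invariant densities is onto, and therefore open.

The Weyl tensor at $z$ (the Cotton tensor if $n=3$) is a rational function of this jet. It is not identically zero. Indeed, in coordinates where $X$ is a translation, the invariant metrics include the product of a line with an arbitrary metric of dimension $n-1$. So the elements of $\mathcal U$ for which this tensor is nonzero at $z$ form a dense open subset. Letting $z$ run over a countable dense subset of $U\cap\{y_+y_-\ne0\}$ and applying Baire's theorem, we obtain the required conformal class.
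\end{proof}

\end{document}
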